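\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,natbib,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Debiasing in Distribution:\\ Gaussian Statistics from Unknown Laws up to Dimension $n/\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Higher-order debiasing corrects the expectation of one smooth functional of a mean. This paper shows that the whole law of the sample mean can be corrected. Given $n$ observations from an unknown distribution on $\R^d$ with mean $\theta$ and covariance at most $\Sigma$, an explicit multiplier scheme returns a vector whose law is within $n^{-A}$ of $\Nc(\theta,\Sigma/m)$ in total variation. Here $A$ is arbitrary and $m=(1-o(1))n$. For sub-Gaussian or norm-bounded observations it suffices that $d\log n=o(n)$, whereas the central limit theorem requires $d^2=o(n)$. For norm-bounded observations this condition is also necessary, for any method. Every procedure for the Gaussian shift model therefore applies to an unknown distribution, for any functional and any bounded loss, with a vanishing loss of sample size. The covariance may be unknown. For the projection parameter of a misspecified regression, and for a column of a precision matrix, we obtain the same Gaussian approximation for the entire vector, with the efficient covariance, when $d\log^4n=o(n)$.
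\end{abstract}

\section{Introduction}

Let $W_1,\dots,W_n$ be independent draws from an unknown distribution $P$ on $\R^d$ with mean $\theta=\theta(P)$ and covariance $\Sigma$, and suppose that we want to learn about $f(\theta)$. The problem is best understood in the Gaussian shift model
\begin{equation}\label{eq:shift}
Z\sim\Nc(\theta,\Sigma/n),\qquad \Sigma\text{ known}.
\end{equation}
There one has optimal estimators of smooth functionals \citep{KZ21} and of non-smooth ones \citep{CL11}, exact confidence sets, and exact inference after selection \citep{LSST16}.

For fixed $d$, the central limit theorem carries much of this theory over to general $P$. In high dimensions it does not. Even for light-tailed observations, a uniform normal approximation of the sample mean can fail unless $d^2=o(n)$ \citep{Po86}. Beyond this barrier the theory has been rebuilt one problem at a time. \citet{CK26} do so for smooth functionals. They cancel the bias of a plug-in estimator by $U$-statistics of growing order, and obtain asymptotic normality in nearly proportional dimension.

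We ask whether the correction can be made once, before a functional or a loss is chosen. For a class $\Pc$ of distributions with covariance at most $I$, put
\begin{equation}\label{eq:deficiency}
\Delta_{n,m}(\Pc)=\inf_{\hat\theta}\ \sup_{P\in\Pc}\ \TV\big(\Lc_P(\hat\theta),\ \Nc(\theta(P),I/m)\big),
\end{equation}
where the infimum is over randomized statistics of $W_1,\dots,W_n$. This is the deficiency of \citet{LC64}. When it is small, $n$ observations from an unknown law can stand in for $m$ Gaussian observations in every decision problem. We show that it is small with $m\sim n$ far beyond the range of the central limit theorem, and we locate the dimension at which this stops.

\subsection{Related Works}

One line of work debiases a given functional. \citet{KZ21} and \citet{ZL19} treat the model \eqref{eq:shift}, and the latter ask whether their results extend to general distributions. \citet{Ko22} extends the iterated bootstrap to models that admit a sufficiently accurate Gaussian approximation. \citet{ZLZ21} and \citet{CK26} avoid such approximations through degenerate $U$-statistics. Related corrections for the inverse Gram matrix appear in \citet{CKR23} and \citet{LLGL26}. All of these results concern one smooth scalar target. Our construction starts from the same expansion, applied to the Gaussian density as a function of its mean.

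A second line keeps the sample mean and restricts the events, for example to convex sets \citep{Be03} or to rectangles \citep{CCK17}. We keep all Borel sets and change the statistic.

A third line compares experiments. Density estimation is asymptotically equivalent to white noise for smoothness above $1/2$ \citep{Nu96,BCLZ04}. For multinomial experiments with $d$ cells of comparable probability, \citet{Ca02} bounds the distance to a Gaussian experiment by a multiple of $d\log d/\sqrt n$. Closest to us in method are average-case reductions. The rejection kernels of \citet{BBH18} map Bernoulli variables to Gaussian ones. \citet{LBP24} obtain reductions between location models by removing the negative part of a signed kernel. Those reductions use a known noise distribution and act on independent coordinates. Here the distribution is unknown and its coordinates may depend on each other arbitrarily.

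We also use three familiar devices: the Poisson product estimator of an exponential \citep{BPRF06}, multipliers with prescribed moments \citep{Ma93}, and Gaussian noise added to bring a covariance up to a prescribed value \citep{AKW12,BB20}.

\subsection{Contributions}

Our first contribution is a statistic whose law is Gaussian up to an exponentially small error (Theorem~\ref{thm:main}). It is a multiplier average plus Gaussian noise, and it costs one weighted sample covariance and one matrix square root. For sub-Gaussian or norm-bounded observations it gives $\Delta_{n,m}\le n^{-A}$ with $m=(1-o(1))n$ whenever
\[
d\log n=o(n).
\]
An analogous statement holds when the covariance is unknown (Theorem~\ref{thm:mean}). To our knowledge, no reduction of this kind was previously available beyond $d^2=o(n)$.

Our second contribution is a matching lower bound. For norm-bounded observations, the reduction is possible with $m\sim n$ if and only if $d\log n=o(n)$. It is possible with $m\asymp n$ if and only if $d\log n=O(n)$ (Corollary~\ref{cor:iff}). For sub-Gaussian observations we determine the threshold up to one logarithm.

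Our third contribution concerns the two applications of \citet{CK26}, projection parameters and precision matrices. We construct an efficient estimator of the whole $d$-dimensional vector that is Gaussian in total variation, with a reported covariance, when $d\log^4n=o(n)$ (Theorem~\ref{thm:reg}).

These conclusions need stronger tail conditions than those of \citet{CK26}, and they do not cover their infinite-dimensional setting. Some condition beyond two moments is unavoidable (Remark~\ref{rem:two}).

\subsection{Notation and Preliminaries}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_q$ for the $L^q$ norm. For $M\succ0$, let $|x|_M=(x^\top M^{-1}x)^{1/2}$. The total variation distance is $\TV(\mu,\nu)=\sup_D|\mu(D)-\nu(D)|$. The letter $G$ denotes a standard Gaussian variable or vector independent of everything else, and $\phi_t$ is the density of $\Nc(0,t)$. Constants $c,C>0$ may change from line to line. They are absolute unless a dependence is stated. Throughout, $n\ge3$.

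We call statistics $(\hat\theta,\hat\Sigma)$ an \emph{$\epsilon$-Gaussian pair for $\theta$} if
\[
\TV\Big(\Lc(\hat\theta,\hat\Sigma),\ \Lc\big(\theta+n^{-1/2}\hat\Sigma^{1/2}G,\ \hat\Sigma\big)\Big)\le\epsilon .
\]
Up to an error $\epsilon$, such a pair is an observation from \eqref{eq:shift} with known covariance $\hat\Sigma$.

\subsection{Problem Setup and Methods}

Let $\xi_1,\xi_2,\dots$ be i.i.d.\ with mean $h$ and $\Eb\xi\xi^\top\preceq M$. In the applications, $\xi$ is an observation centered at a pilot estimate, or a score.

We first give the motivation. If $\varphi$ is the density of $\Nc(0,M/m)$, the density we want is $e^{-h\cdot\nabla}\varphi$. Expanding it in $U$-statistics of all orders, with a Poisson$(\lambda)$ sample size $N$, gives the unbiased estimator
\[
\prod_{i\le N}(1+D_i)\,\varphi,\qquad D_i=-\lambda^{-1}\xi_i\cdot\nabla .
\]
This function takes negative values, so we cannot sample from it. However, each factor differentiates in only one direction. Translating a Gaussian by $\zeta\xi_i/\lambda$ and subtracting $v\xi_i\xi_i^\top/\lambda^2$ from its covariance amounts to applying $\exp(\zeta D_i-vD_i^2/2)$. We therefore look for a random pair $(\zeta,v)$ with
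\[
\Eb\exp(\zeta D-vD^2/2)\approx1+D .
\]
The covariance used up in total is about $\Eb v\cdot M/\lambda$. One can take $v$ constant and let $\zeta$ have density proportional to $(1+x/v)_+\phi_v(x)$. This needs $v\asymp\log n$, and loses that factor in sample size. The next proposition achieves exponential accuracy with $\Eb v$ close to one.

\begin{proposition}\label{prop:marks}
For every $\eta\in(0,1/8]$ there is an explicit random pair $(\zeta,v)\in\R\times[1,\infty)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Pb(v>t)\le Ce^{-c\eta^2t}$ for all $t\ge0$, and $\Eb e^{\gamma v}\le1+(1+\eta)\gamma$ for some $\gamma\ge c\eta^2$.
\item Let $V\ge C\eta^{-2}$, let $\psi:\R\to[0,1]$ be measurable, and put $g(x,t)=\Eb\psi(x+\sqrt{V-t}\,G)$ for $t\le V$. Then
\[
\Big|\Eb\big[g(\zeta,v)\one\{v\le V\}\big]-g(0,0)-\partial_xg(0,0)\Big|\le Ce^{-c\eta^2V}.
\]
\end{enumerate}
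\end{proposition}

The pair equals $(1,1)$ except with probability $O(\eta^3)$. The rare remaining values are large, and they cancel the higher cumulants produced by the common value.

To define the statistic, fix $M\succ0$, $R\ge1$ and $\eta\in(0,1/8]$, and put
\[
\lambda=(1-\eta)n,\qquad m=(1-4\eta)n,\qquad \tilde\xi_i=\xi_i\one\{|\xi_i|_M\le R\}.
\]
Draw $N\sim\mathrm{Poisson}(\lambda)$ and i.i.d.\ pairs $(\zeta_i,v_i)$ from Proposition~\ref{prop:marks}, independently of each other and of the data. Set
\begin{equation}\label{eq:stat}
\widehat Z=\frac1\lambda\sum_{i\le N}\zeta_i\tilde\xi_i+S^{1/2}G,\qquad
S=\frac Mm-\frac1{\lambda^2}\sum_{i\le N}v_i\tilde\xi_i\tilde\xi_i^\top .
\end{equation}
If $N>n$ or $S\not\succeq0$, set $\widehat Z=0$. The multipliers have a fixed law on the plane that depends only on $\eta$. Once they are drawn, \eqref{eq:stat} takes $O(nd^2+d^3)$ operations.

\section{Results for the Mean}

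\subsection{Total Variation Bounds}

\begin{theorem}\label{thm:main}
Let $\xi_1,\dots,\xi_n$ be i.i.d.\ in $\R^d$ with mean $h$ and $\Eb\xi\xi^\top\preceq M$. Then
\[
\TV\big(\Lc(\widehat Z),\ \Nc(h,M/m)\big)\le Cn\exp\Big(-\frac{c\,\eta^3n}{R^2}\Big)+\sqrt n\,\Big|\Eb\big[\xi\one\{|\xi|_M>R\}\big]\Big|_M .
\]
The last term is at most $\{n\,\Pb(|\xi|_M>R)\}^{1/2}$.
\end{theorem}

The bound involves no skewness and no smoothness of the law of $\xi$, which may be discrete. The dimension enters only through $R$. For bounded observations and fixed $\eta$, the error is exponentially small in $n/R^2$, whereas a Berry--Esseen bound for the sample mean is in general at least of order $n^{-1/2}$.

\subsection{Known and Unknown Covariance}

Consider the following tail condition.
\begin{enumerate}[label=\textbf{(T)}]
\item $\Pb\big(|W-\theta|>\kappa\sqrt{d+t}\big)\le e^{-t}$ for all $t>0$.
\end{enumerate}
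It holds if $|W-\theta|\le\kappa\sqrt d$. It also holds for sub-Gaussian vectors, with $\kappa$ a multiple of the sub-Gaussian norm. Among distributions with covariance at most $I$, we use three classes:
\begin{itemize}
\item $\Pc_{\rm T}(\kappa)$, those satisfying (T);
\item $\Pc_{\rm B}$, those with $|W-\theta|\le2\sqrt d$;
\item $\Pc_q(\kappa)$, those with $\sup_{|u|=1}\|\ip{u,W-\theta}\|_q\le\kappa$.
\end{itemize}
Put
\[
\eta_n=\Big\{\frac{(d+\log n)\log n}{n}\Big\}^{1/3}.
\]

\begin{theorem}\label{thm:mean}
Fix $\kappa,A\ge1$. There is $C=C(\kappa,A)$ such that the first two statements hold whenever $C\eta_n\le1/2$.
\begin{enumerate}
\item $\Delta_{n,m}(\Pc_{\rm T}(\kappa))\le n^{-A}$ for $m=(1-C\eta_n)n$.
\item There are statistics $(\hat\theta,\hat\Sigma)$ with the following property. Suppose that $\Sigma\succ0$ is arbitrary and that $\Sigma^{-1/2}W$ satisfies (T). Then $(\hat\theta,\hat\Sigma)$ is an $n^{-A}$-Gaussian pair for $\theta$, and with probability at least $1-n^{-A}$,
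\[
\Sigma\preceq\hat\Sigma\preceq(1+C\eta_n)\Sigma .
\]
\item If $q>2$ and $d\log n=o\big(n^{(q-2)/(q-1)}\big)$, then $\Delta_{n,m}(\Pc_q(\kappa))\to0$ for some $m=(1-o(1))n$.
\end{enumerate}
In each case the statistic is \eqref{eq:stat}, applied to observations centered at a pilot mean.
\end{theorem}

The second statement gives a pivot $\sqrt n\,\hat\Sigma^{-1/2}(\hat\theta-\theta)$ that is standard normal on all Borel sets up to $n^{-A}$, with no first-order loss of efficiency. The third shows that four moments allow $d\log n=o(n^{2/3})$, which is already beyond the range of the central limit theorem.

\section{Results on the Dimension Threshold}

For $g>0$ let $\varepsilon(g)=e^{-g}-1+g$. The ratio $2\varepsilon(g)/g^2$ is smaller than one, and it tends to zero as $g\to\infty$.

\begin{theorem}\label{thm:lower}
Let $n\to\infty$. If for some $g>0$
\[
\liminf\frac{d\log d}{n}>\varepsilon(g)\qquad\text{and}\qquad\liminf\frac mn>\frac{2\varepsilon(g)}{g^2},
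\]
then $\Delta_{n,m}(\Pc_{\rm B})\to1$.
\end{theorem}

The proof exhibits a search problem that the Gaussian observation solves with probability tending to one, and that the sample solves with probability tending to zero.

\begin{corollary}\label{cor:iff}
There is a sequence $m=(1-o(1))n$ with $\Delta_{n,m}(\Pc_{\rm B})\to0$ if and only if $d\log n=o(n)$. There is a sequence $m\asymp n$ with $\Delta_{n,m}(\Pc_{\rm B})\to0$ if and only if $d\log n=O(n)$.
\end{corollary}

The distributions used in Theorem~\ref{thm:lower} are not uniformly sub-Gaussian. The next result shows that lighter tails can gain at most the logarithm.

\begin{proposition}\label{prop:gauss}
Let $\Pc_{\rm G}=\{\Nc(\theta,\Sigma):\theta\in\R^d,\ \Sigma\preceq I\}$. If $d/n\to\infty$ and $\liminf m/n>0$, then $\Delta_{n,m}(\Pc_{\rm G})\to1$.
\end{proposition}

We do not know the exact threshold for sub-Gaussian laws, or whether the exponent in Theorem~\ref{thm:mean}(3) is optimal.

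\begin{remark}\label{rem:two}
Two moments are not enough, even for $d=1$. Let $W=\pm p^{-1/2}B$ with $B\sim\mathrm{Bernoulli}(p)$ and $p=a/n$. The samples under the two signs are at distance at most $a$. The two Gaussian targets are at distance $2\Phi(\sqrt{am/n})-1$, where $\Phi$ is the normal distribution function. If $m\asymp n$ and $a$ is a small constant, the second distance exceeds the first by a constant. Hence the deficiency does not vanish.
\end{remark}

\section{Applications}

\subsection{Arbitrary Functionals and Losses}

Fix any $\Theta\subseteq\R^d$, any action space, and any loss $\ell(\theta,a)\in[0,1]$. Let $\mathcal R_{\rm G}(m)$ be the minimax risk over $\Theta$ based on $Z\sim\Nc(\theta,I/m)$. Let $\mathcal R(n)$ be the minimax risk based on $n$ observations from $P\in\Pc_{\rm T}(\kappa)$ with $\theta(P)\in\Theta$.

\begin{corollary}\label{cor:risk}
For $\kappa\ge2$, under the condition of Theorem~\ref{thm:mean},
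\[
\mathcal R_{\rm G}(n)\ \le\ \mathcal R(n)\ \le\ \mathcal R_{\rm G}\big((1-C\eta_n)n\big)+n^{-A}.
\]
\end{corollary}

\begin{proof}
The class $\Pc_{\rm T}(\kappa)$ contains $\Nc(\theta,I)$, and in that submodel the sample mean is sufficient. This gives the first inequality. For the second, run any Gaussian procedure on the statistic of Theorem~\ref{thm:mean}(1).
\end{proof}

The transfer holds at each $\theta$ separately, and it preserves the law of the output and polynomial running time. It applies without further analysis to the bootstrap chains of \citet{KZ21}, the Fourier estimators of \citet{ZL19}, and the estimator of the $\ell_1$ norm of \citet{CL11}. It also applies to statements that are not about moments. Coverage probabilities and false discovery rates change by at most $n^{-A}$. The conditional inference of \citet{LSST16} keeps its level up to $O(n^{B-A})$ on selection events of probability at least $n^{-B}$, for $B<A$.

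\subsection{Projection Parameters and Precision Matrices}

Suppose that we observe $n$ i.i.d.\ copies of $(X,U)\in\R^d\times\R^d$. In this subsection $\Sigma=\Eb XX^\top\succ0$, and
\[
\beta=\Sigma^{-1}\Eb U,\qquad \Psi(y)=U-XX^\top y,\qquad H=\Eb\,\Psi(\beta)\Psi(\beta)^\top,\qquad \Omega=\Sigma^{-1}H\Sigma^{-1}.
\]
For $U=XY$, the vector $\beta$ is the projection parameter of a response $Y$ on $X$, and $\Omega$ is the sandwich covariance. No linear model is assumed. For a constant $U=w$, the target is $\Sigma^{-1}w$.

\begin{enumerate}[label=\textbf{(R)}]
\item $H\succeq\Sigma/\kappa$, and for all unit vectors $u$ and all $q\ge2$,
\[
\|\ip{u,\Sigma^{-1/2}X}\|_q\le\kappa\sqrt q,\qquad \|\ip{u,\Sigma^{-1/2}\Psi(\beta)}\|_q\le\kappa q .
\]
\end{enumerate}
For sub-Gaussian $\Sigma^{-1/2}X$, the last condition holds in regression when the residual is sub-Gaussian. It holds for the precision matrix when $w^\top\Sigma^{-1}w$ is bounded.

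\begin{theorem}\label{thm:reg}
Fix $\kappa,A\ge1$ and suppose that $d\log^4n=o(n)$. There are statistics $(\hat\beta,\hat\Omega)$, computed from $O(\log n)$ applications of \eqref{eq:stat}, such that the following holds for all large $n$, uniformly over distributions satisfying (R). The pair $(\hat\beta,\hat\Omega)$ is an $n^{-A}$-Gaussian pair for $\beta$, and with probability at least $1-n^{-A}$,
\[
\big\|\Omega^{-1/2}\hat\Omega\,\Omega^{-1/2}-I\big\|=o(1).
\]
\end{theorem}

Inference on $\beta$ under misspecification thus reduces to the Gaussian shift model with known covariance. For comparison, \citet{CK26} obtain a normal approximation for one linear contrast, with an error bound of order at least $(d/n)^{1/3}$. They need only finite moments and $d\log^2n=o(n)$. We have not tried to optimize the power of the logarithm.

Applying Theorem~\ref{thm:mean} to $(XX^\top,U)$ would require $d^2\ll n$. We instead run a Newton iteration in which each score is made Gaussian by \eqref{eq:stat}. The iterates are then Gaussian, but their covariance involves the unknown $\Sigma$. We remove this dependence by injecting one common Gaussian vector at every step, with weights given by the Taylor coefficients of a square root.

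\appendix

\section{Proofs of Main Results}

\subsection{Proof of Proposition~\ref{prop:marks}}

The functions
\[
u_t(x)=(1+x/t)\phi_t(x),\qquad k_t(x)=\phi_{t-1}(x-1)
\]
solve the heat equation $\partial_t=\frac12\partial_x^2$. In (ii) we have $g(0,0)+\partial_xg(0,0)=\int\psi u_V$. An atom of $(\zeta,v)$ at $(x_0,t)$ contributes $\int\psi(x)\phi_{V-t}(x-x_0)\,dx$ to the expectation. We must therefore place positive heat sources whose combined effect at time $V$ is close to $u_V$. Most of the mass goes to $(1,1)$, which produces $k_V$.

\paragraph{Step 1: the remainder is positive in a cone.}
Let $s=c_0\eta$ for a small absolute constant $c_0$, and let $t_0=8/s^2$. For $x=\sigma t$,
\[
\log\frac{k_t(x)}{\phi_t(x)}=\frac12\log\frac t{t-1}-\frac1{2(t-1)}+\frac t{t-1}\Big(\sigma-\frac{\sigma^2}2\Big),\qquad
\log\frac{u_t(x)}{\phi_t(x)}=\log(1+\sigma).
\]
For $|\sigma|\le1/2$ and $t\ge2$, the two expressions differ by $O(|\sigma|^3+|\sigma|/t+t^{-2})$. Hence there is an absolute $C_0\ge1$ such that $|k_t/u_t-1|\le C_0s^3$ whenever $t\ge2t_0$ and $|x|\le st$.

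Put $p=8C_0s^3$, and take $c_0$ so small that $p\le1/2$ and $s\le1/4$. Then $r_t=u_t-(1-p)k_t$ satisfies
\begin{equation}\label{eq:cone}
\tfrac12p\,\phi_t(x)\le r_t(x)\le2p\,\phi_t(x)\qquad\text{for }t\ge2t_0,\ |x|\le st .
\end{equation}

\paragraph{Step 2: a nonnegative supersolution.}
Let $b_t=4p\,\phi_{t-t_0}$ for $t\ge2t_0$. With $\varrho=t/(t-t_0)\in[1,2]$,
\[
b_t(\sigma t)/\phi_t(\sigma t)=4p\sqrt\varrho\,\exp(-\varrho t_0\sigma^2/2).
\]
At $|\sigma|=s$ this ratio is at most $4\sqrt2e^{-4}p<p/2$. For $|\sigma|\le s/4$ it is at least $4e^{-1/2}p>2p$. By \eqref{eq:cone}, $b_t<r_t$ at $|x|=st$, and $b_t>r_t$ for $|x|\le st/4$. Define
\[
q_t=(b_t-r_t)_+\one\{|x|\le st\},\qquad w_t=b_t-q_t .
\]
Then $q_t$ is continuous, $0\le w_t\le b_t$, and $w_t=r_t$ for $|x|\le st/4$. We claim that
\begin{equation}\label{eq:super}
w_t*\phi_{t'-t}\le w_{t'}\qquad\text{for }2t_0\le t<t'.
\end{equation}
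The function $(\tau,x)\mapsto q_t*\phi_{\tau-t}(x)-(b_\tau-r_\tau)(x)$ solves the heat equation in $\{t<\tau\le t',\ |x|<s\tau\}$. It is continuous up to the boundary, and it is nonnegative on the base and on both sides. By the maximum principle it is nonnegative throughout. Since also $q_t*\phi_{t'-t}\ge0$ everywhere, we obtain $q_t*\phi_{t'-t}\ge q_{t'}$. As $b_t*\phi_{t'-t}=b_{t'}$, this proves \eqref{eq:super}.

\paragraph{Step 3: the supersolution is close to the remainder.}
We have
\[
\int|w_t-r_t|\le\int_{|x|>st/4}\big(b_t+p\,k_t+|u_t-k_t|\big).
\]
The first two terms contribute at most $Cp\,e^{-cs^2t}$. For the third, let $\mathrm{He}_j$ be the probabilists' Hermite polynomials. Their generating function gives $\int k_t(x)\mathrm{He}_j(x/\sqrt t)\,dx=\mathrm{He}_j(1)\,t^{-j/2}$. The corresponding integrals for $u_t$ are $1,t^{-1/2},0,0,\dots$. Now $\mathrm{He}_0(1)=\mathrm{He}_1(1)=1$ and $\mathrm{He}_2(1)=0$, and Cram\'er's inequality gives $\mathrm{He}_j(1)^2\le Cj!$. By Parseval's identity,
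\[
\int\frac{(u_t-k_t)^2}{\phi_t}=\sum_{j\ge3}\frac{\mathrm{He}_j(1)^2}{j!\,t^j}\le Ct^{-3}\le Cp^2 .
\]
The Cauchy--Schwarz inequality on $\{|x|>st/4\}$ now yields
\begin{equation}\label{eq:close}
\int|w_t-r_t|\le Cp\,e^{-cs^2t}\qquad\text{for }t\ge2t_0 .
\end{equation}

\paragraph{Step 4: the law of $(\zeta,v)$.}
Let $t_j=2^jt_0$, and put
\[
\ell_1=w_{t_1},\qquad \ell_j=w_{t_j}-w_{t_{j-1}}*\phi_{t_j-t_{j-1}}\quad(j\ge2).
\]
These functions are nonnegative by \eqref{eq:super}. Define
\[
\Pb\big((\zeta,v)=(1,1)\big)=1-p,\qquad \Pb(\zeta\in dx,\ v=t_j)=\ell_j(x)\,dx .
\]
We have $\sum_{i\le j}\int\ell_i=\int w_{t_j}$ and $\int r_t=p$. By \eqref{eq:close}, this is a probability law and $\Pb(v>t_j)\le Cp\,e^{-cs^2t_j}$. After adjusting the constants, $\Pb(v>t)\le Cp\,e^{-cs^2t}$ for all $t\ge1$. With this $c$, take $\gamma=cs^2/2$. Then
\[
\Eb e^{\gamma v}-1=\int_0^\infty\gamma e^{\gamma t}\,\Pb(v>t)\,dt\le e^\gamma-1+\frac{C\gamma p}{s^2}\le\gamma(1+Cs).
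\]
This proves (i) if $c_0$ is small enough.

For (ii), let $t_j\le V<t_{j+1}$ with $j\ge1$. Telescoping gives
\[
\Eb\big[g(\zeta,v)\one\{v\le V\}\big]=\int\psi\cdot\big[\big((1-p)k_{t_j}+w_{t_j}\big)*\phi_{V-t_j}\big].
\]
Since $u_V=\big((1-p)k_{t_j}+r_{t_j}\big)*\phi_{V-t_j}$ and $t_j>V/2$, the claim follows from \eqref{eq:close}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

By a linear change of coordinates, take $M=I$. Truncation preserves the bound $\Eb\xi\xi^\top\preceq I$. It changes the mean by $e=\Eb[\xi\one\{|\xi|>R\}]$, which moves the Gaussian target by at most $\sqrt m\,|e|$ in total variation. Also $|e|\le\Pb(|\xi|>R)^{1/2}$, by the Cauchy--Schwarz inequality in each direction. We may therefore assume that $|\xi|\le R$.

Put $V=\eta\lambda/R^2$. If Proposition~\ref{prop:marks}(ii) does not apply to this $V$, then $\eta^3n/R^2$ is bounded and the theorem is trivial. We may likewise assume that $R^2\le n$.

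Extend the data to an infinite i.i.d.\ sequence, and let $N=N_1$ for a Poisson process $(N_t)$ of rate $\lambda$. With $a_i=\xi_i/\lambda$, define
\[
x_t=\sum_{i\le N_t}\zeta_ia_i+(1-t)h,\qquad S_t=\frac Im-\sum_{i\le N_t}v_ia_ia_i^\top .
\]
Let $\tau$ be the first arrival time at which $v_i>V$ or $S_t\not\succ(\eta/\lambda)I$.

\paragraph{Step 1: the covariance is rarely exhausted.}
Since $1/m\ge(1+3\eta)/\lambda$, the second stopping condition can occur by time one only if
\[
\|Q\|\ge(1+2\eta)\lambda/R^2,\qquad\text{where } Q=\sum_{i\le N}v_i\xi_i\xi_i^\top/R^2 .
\]
Take $\gamma$ from Proposition~\ref{prop:marks}(i), and put $b=(1+\eta)\gamma/R^2$. By convexity of the exponential,
\[
0\preceq B:=\Eb\exp(\gamma v\xi\xi^\top/R^2)-I\preceq b\,\Eb\xi\xi^\top .
\]
Hence $B\preceq bI$ and $\tr B\le bR^2$. For independent symmetric matrices $X_i$, \citet[Lemma 3.4]{Tr12} states that $\Eb\tr\exp(\sum X_i)\le\tr\exp(\sum\log\Eb e^{X_i})$. Using convexity once more,
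\[
\Eb\big[\tr(e^{\gamma Q}-I)\mid N\big]\le\tr\big((I+B)^N-I\big)\le R^2\big((1+b)^N-1\big).
\]
The expectation of the right side is $R^2(e^{\lambda b}-1)$. We apply Markov's inequality and the bound $(e^x-1)/(e^y-1)\le e^{x-y}$ for $0<x\le y$. Adding the probability of an arrival with $v_i>V$ gives
\begin{equation}\label{eq:stop}
\Pb(\tau\le1)\le R^2e^{-\gamma\eta\lambda/R^2}+\lambda\Pb(v>V)\le Cn\,e^{-c\eta^3n/R^2}.
\end{equation}

\paragraph{Step 2: Gaussian probabilities are nearly a martingale.}
Fix a Borel set $D$, and let $F(x,S)=\Pb(x+S^{1/2}G\in D)$. Define $L_t=F(x_{t\wedge\tau},S_{t\wedge\tau})$, except that $L_t=0$ for $t\ge\tau$ if the arrival at time $\tau$ has $v_i>V$. This is well defined. Indeed, $Va_ia_i^\top\preceq(\eta/\lambda)I$, so an arrival with $v_i\le V$ leaves the covariance positive definite.

Suppose that $t<\tau$ and that the current state is $(x,S)$. For $a=\xi/\lambda$, put
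\[
g_a(y,r)=F(x+ya,\ S-raa^\top),\qquad 0\le r\le V .
\]
Then $g_a(y,r)=\Eb\psi(y+\sqrt{V-r}\,G)$, where $\psi=g_a(\cdot,V)$ takes values in $[0,1]$. Moreover,
\[
\lambda\,\Eb\,\partial_yg_a(0,0)=h\cdot\nabla_xF(x,S).
\]
Between arrivals, $L_t$ changes at rate $-h\cdot\nabla_xF(x,S)$. Arrivals occur at rate $\lambda$ and carry an independent copy of $(\xi,\zeta,v)$. The drift of $L_t$ before $\tau$ is therefore
\[
\lambda\,\Eb\Big[g_a(\zeta,v)\one\{v\le V\}-g_a(0,0)-\partial_yg_a(0,0)\Big].
\]
By Proposition~\ref{prop:marks}(ii), applied conditionally on $\xi$, its absolute value is at most $C\lambda e^{-c\eta^2V}$. The function $F$ and its gradient in $x$ are bounded before $\tau$, so Dynkin's formula gives
\[
|\Eb L_1-L_0|\le C\lambda e^{-c\eta^2V}.
\]

Now $L_0$ is the probability of $D$ under $\Nc(h,I/m)$. On $\{\tau>1,\ N\le n\}$, the variable $L_1$ is the conditional probability that $\widehat Z\in D$, given everything except $G$. Finally, $\Pb(N>n)\le e^{-\eta^2n/2}$. Together with \eqref{eq:stop}, these facts prove the theorem. \qed

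\subsection{Proof of Theorem~\ref{thm:mean}}

We use the following consequence of the matrix Bernstein inequality \citep[Theorem 1.4]{Tr12}. Let $B\ge4$ and $R\ge1$. Let $\xi$ have dimension at most $n$, with $\|\Eb\xi\xi^\top\|\le C$, $\Eb|\xi|^4\le Cn^2$ and $\Pb(|\xi|>R)\le n^{-B}$. If $R^2\log n\le n_0\le n$, then with probability at least $1-2n^{1-B}$,
\begin{equation}\label{eq:bern}
\Big\|\frac1{n_0}\sum_{i\le n_0}\xi_i\xi_i^\top-\Eb\xi\xi^\top\Big\|\le C_B\sqrt{\frac{R^2\log n}{n_0}} .
\end{equation}
To see this, apply that inequality to the vectors truncated at $R$. Truncation changes the second moment by at most $Cn^{1-B/2}$.

\paragraph{Parts 1 and 2.}
Let $B=2A+6$, $R_0=\kappa\sqrt{d+B\log n}$ and $\eta=C_1\eta_n$, where $C_1=C_1(\kappa,A)$ is large. Taking the constant $C$ in the theorem large ensures that $\eta\le1/8$. Let $b$ and $\hat\Sigma_0$ be the sample mean and sample covariance of the first $\lceil\eta n\rceil$ observations. In part 2 we may take $\Sigma=I$, because the procedure below is affine equivariant in law.

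Apply \eqref{eq:bern} to the vector $(1,W-\theta)$. With probability at least $1-2n^{1-B}$,
\[
|b-\theta|\le\eta,\qquad\|\hat\Sigma_0-\Sigma\|\le2\eta .
\]
Put $M=(1+\eta)I$ in part 1, and $M=(1+4\eta)\hat\Sigma_0$ in part 2. On the above event, the vectors $\xi_i=W_i-b$ formed from the remaining observations satisfy, conditionally on the pilot,
\[
\Eb\xi\xi^\top\preceq(1+\eta^2)I\preceq M,\qquad \Pb\big(|\xi|_M>R_0+1\big)\le n^{-B}.
\]
Apply Theorem~\ref{thm:main} to them with $R=R_0+1$, and set $\hat\theta=b+\widehat Z$. If $C_1$ is large, the conditional law of $\hat\theta$ is within $n^{-A-1}$ of $\Nc(\theta,M/m')$, where $m'=(1-O(\eta))n$. For part 1, add independent Gaussian noise to reach the covariance $I/m$. For part 2, take $\hat\Sigma=nM/m'$.

\paragraph{Part 3.}
Use the same pilot mean, with $M=(1+\eta)I$ and $R^2=\eta^4n/\log n$. By Chebyshev's inequality, $|b-\theta|^2\le\eta$ with probability at least $1-d/(\eta^2n)$. On this event, $\|\ip{u,\xi}\|_q\le\kappa+1$ for unit vectors $u$, and so $\|\,|\xi|\,\|_q\le(\kappa+1)\sqrt d$. By the inequalities of H\"older and Markov, the truncation term in Theorem~\ref{thm:main} is at most
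\[
\sqrt n\,(\kappa+1)^q\Big(\frac{d\log n}{\eta^4n}\Big)^{(q-1)/2}.
\]
The other term is $Cn^{1-c/\eta}$. All three errors vanish if $\eta\to0$ slowly enough. \qed

\section{Proofs of the Lower Bounds}

The deficiency is nondecreasing in $m$, since one can add Gaussian noise. For the classes considered here it is also nondecreasing in $d$, since one can pad with zeros.

\subsection{Proof of Theorem~\ref{thm:lower}}

By monotonicity we may assume that $d\log d/n\to\epsilon$ and $m/n\to\mu$, where $\epsilon>\varepsilon(g)$ and $\mu>2\epsilon/g^2$. Fix $a\in(0,1)$ so small that $\gamma=ga/2<1$ and
\begin{equation}\label{eq:a}
\frac a2\sqrt{\frac{g^2\mu}{2\epsilon}}>1-\s\sqrt{1-a}.
\end{equation}

Mark each coordinate independently with probability $\pi=d^{-a}$, and let $\sigma_j\in\{0,1\}$ be the marks. Put
\[
p_j=\frac{1-\gamma\sigma_j}{d},\qquad T=\sum_jp_j,\qquad x^2=d\Big(1-\frac1{\log d}\Big).
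\]
Under $P_\sigma$, let $W=xe_j$ with probability $p_j/T$. With probability tending to one, $T\ge1-1/\log d$. In that case $\Eb WW^\top\preceq I$ and $P_\sigma\in\Pc_{\rm B}$. The task is to name a marked coordinate.

\paragraph{The Gaussian observation succeeds.}
The marked coordinates of $\theta$ are smaller than the others by $(1+o_P(1))\gamma/\sqrt d$. In units of $m^{-1/2}$, this gap is asymptotic to $\sqrt{2\log d}$ times the left side of \eqref{eq:a}. In the same units, the minimum of the noise is $-(1+o_P(1))\sqrt{2(1-a)\log d}$ over the marked coordinates, and $-(1+o_P(1))\sqrt{2\log d}$ over the others. By \eqref{eq:a}, the smallest coordinate of $Z\sim\Nc(\theta,I/m)$ is marked with probability tending to one.

\paragraph{The sample fails.}
Let $n'=n(1+2/\log d)$, and let $N_j\sim\mathrm{Poisson}(n'p_j)$ be independent given $\sigma$. Their sum exceeds $n$ with probability tending to one. A random ordering of the counts then provides $n$ i.i.d.\ draws from $P_\sigma$. It is therefore enough to treat rules based on the counts.

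Put $\Lambda=n'/d\sim\epsilon^{-1}\log d$. The likelihood ratio in favor of $\sigma_j=1$ is $L_j=e^{\gamma\Lambda}(1-\gamma)^{N_j}$, and the posterior probability that $\sigma_j=1$ is at most $2\pi L_j$. Let $k=2/a$. For every rule $\hat\jmath$ and every $\omega>0$,
\[
\Pb(\sigma_{\hat\jmath}=1)\le2\omega+d\pi\,\Pb(\pi L_1>\omega\mid\sigma_1=1)\le2\omega+\omega^{1-k}d\pi^k\,\Eb[L_1^k\mid\sigma_1=0].
\]
Here $d\pi^k=1/d$. Since $k\gamma=g$,
\[
\Eb[L_1^k\mid\sigma_1=0]=\exp\big\{\Lambda\big(k\gamma+(1-\gamma)^k-1\big)\big\}\le e^{\Lambda\varepsilon(g)}=d^{\,\varepsilon(g)/\epsilon+o(1)}.
\]
As $\varepsilon(g)<\epsilon$ and $\omega$ is arbitrary, the success probability tends to zero uniformly over rules.

In particular, for any statistic $\hat\theta$, the smallest coordinate of $\hat\theta$ is marked with probability $o(1)$. Comparing with the Gaussian observation gives $\Delta_{n,m}(\Pc_{\rm B})\ge1-o(1)$. \qed

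\subsection{Proof of Corollary~\ref{cor:iff}}

Suppose that $d\log n\ne o(n)$. Along a subsequence, $d\log d/n$ is bounded away from zero, and Theorem~\ref{thm:lower} applies with a small $g$. If $d\log n\ne O(n)$, then along a subsequence it applies with every $g$. This proves both necessity statements.

Sufficiency of $d\log n=o(n)$ is Theorem~\ref{thm:mean}(1). Suppose now that $d\log n\le C'n$. Center the second half of the sample at the mean $b$ of the first half. We have $|b-\theta|\le1$ with probability $1-O(d/n)$. Apply Theorem~\ref{thm:main} with $\eta=1/8$, $M=KI$ and $R=1\vee3\sqrt{d/K}$. The truncation term is zero, and the other term vanishes if $K=K(C')\ge2$ is a large constant. \qed

\subsection{Proof of Proposition~\ref{prop:gauss}}

Assume that $d$ is even and that $m=\mu n$ for a constant $\mu\in(0,1]$. Let $\Pi$ be a uniformly random orthogonal projection of rank $d/2$. Let $\theta\sim\Nc(0,d^2I)$ independently, and let $W_i\sim\Nc(\theta,\Pi)$. Given $\Pi$, the error $e=\bar W-\theta\sim\Nc(0,\Pi/n)$ is independent of the residuals $\mathcal E=(W_i-\bar W)_{i\le n}$.

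Since $\Eb|e|/d\to0$, we may treat $\bar W$ as independent of $(\Pi,e,\mathcal E)$, at a cost $o(1)$ in total variation. For any statistic $\hat\theta$, the vector $y=\hat\theta-\bar W$ is then conditionally independent of $(\Pi,e)$ given $\mathcal E$. Put $J=2\Pi-I$ and $z=\sqrt m(\hat\theta-\theta)=\sqrt m(y+e)$, so that
\[
z^\top Jz=m\,y^\top Jy+2m\,y^\top e+m|e|^2 .
\]
The last term is $(1+o_P(1))\mu d/2$. On $\{|z|^2\le2d\}$ we therefore have $m|y|^2=O_P(d)$, and the middle term is $O_P(\sqrt d)$.

Given $\mathcal E$, the range of $\Pi$ is the sum of the span of the residuals and a uniformly random subspace of its orthogonal complement. The complement has dimension $d-n+1$, and the subspace has dimension $d/2-n+1$. The ratio of these dimensions tends to $1/2$, so $y^\top Jy\ge-o_P(1)|y|^2$.

It follows that the event $\{|z|^2\le2d,\ z^\top Jz\le\mu d/4\}$ has probability $o(1)$. For a standard Gaussian $z$ independent of $\Pi$, its probability is $1-o(1)$. \qed

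\section{Proof of Theorem~\ref{thm:reg}}

In this section constants depend on $\kappa$ and $A$, and $n$ is large. Put
\[
L=\log n,\qquad \bar d=d+L,\qquad \eta=(\bar dL^4/n)^{1/6}\to0,\qquad K=\lceil2(A+3)L\rceil,\qquad \rho=\eta^2/K .
\]
Call an event \emph{likely} if its probability is at least $1-Cn^{-A-2}$. We split the sample into two pilot blocks of size $\lceil\eta n\rceil$, then $K$ blocks of size $n'=\lfloor\eta n/K\rfloor$, and a final block of size $(1-O(\eta))n$.

\paragraph{Step 1: pilots.}
From the first block compute the sample Gram matrix $\hat\Sigma_0$ and the estimate $y_{K+1}=\hat\Sigma_0^{-1}\bar U$. By Bernstein's inequality and a net of the sphere \citep[Sections 2.8 and 4.6]{Ve18}, it is likely that
\[
\|\Sigma^{-1/2}\hat\Sigma_0\Sigma^{-1/2}-I\|+|\Sigma^{1/2}(y_{K+1}-\beta)|\le C\sqrt{\bar d/(\eta n)}=C\eta^{5/2}L^{-2}.
\]
Condition on this block and change coordinates so that $\hat\Sigma_0=I$. The symmetric matrix $E=I-\Sigma$ then satisfies $\|E\|\le\rho/2$.

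For fixed $y$, the score $\Psi(y)=\Psi(\beta)-XX^\top(y-\beta)$ has mean $\Sigma(\beta-y)$. Write $H(y)=\Eb\Psi(y)\Psi(y)^\top$ and $D_y=1+|y-\beta|$. Assumption (R) gives $\|\ip{u,\Psi(y)}\|_q\le CD_yq$ for unit vectors $u$. Hence $\|\,|\Psi(y)|\,\|_q\le CD_yq\sqrt d$, and taking $q\asymp L$ yields
\begin{equation}\label{eq:score}
H(y)\preceq CD_y^2I,\qquad \Pb\big(|\Psi(y)|>CD_yL\sqrt d\big)\le n^{-2A-6}.
\end{equation}
Assumption (R) also gives $\|H(y)-H\|\le C|y-\beta|$ when $|y-\beta|\le1$.

Let $\hat H$ be the sample second moment of $\Psi(y_{K+1})$ over the second block. By \eqref{eq:bern}, it is likely that $\|\hat H-H\|\le\eta$. Condition on this block as well. Put $M=\hat H+C_1\eta I$, with $C_1$ so large that
\begin{equation}\label{eq:M}
H(y)\preceq M\qquad\text{whenever }|y-\beta|\le\eta .
\end{equation}
By (R), $M\succeq cI$.

\paragraph{Step 2: the iteration.}
Consider the function
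\[
a(x)=\Big(1-\frac1{2K}\sum_{j=1}^Kx^{2j}\Big)^{1/2}=\sum_{j\ge0}a_jx^j .
\]
It is analytic in a neighborhood of the closed unit disc and bounded by $2$ on that disc, so $|a_j|\le2$. Put
\[
\omega=\frac\eta n,\qquad \tau_j=\frac{\omega}{2K}\,\rho^{-2j},\qquad \alpha_j=\sqrt\omega\,a_j\rho^{-j}.
\]
Draw one vector $z\sim\Nc(0,I)$. For $j=K,K-1,\dots,0$, set
\[
y_j=y_{j+1}+\widehat Z_j+\alpha_jz ,
\]
where $\widehat Z_j$ is the statistic \eqref{eq:stat} computed from the scores $\Psi(y_{j+1})$ of a fresh block. We use $R=C L\sqrt d$ at every step, and choose the other parameters as follows.
\begin{itemize}
\item For $j\ge1$, use a block of size $n'$, the value $1/8$ for the parameter $\eta$ of \eqref{eq:stat}, and the matrix $(n'\tau_j/2)I$. The target covariance is $\tau_jI$.
\item For $j=0$, use the final block, the parameter $\eta$ and the matrix $M$. The target covariance is $M/m$, where $m=(1-O(\eta))n$.
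\end{itemize}
The output is $\hat\beta=y_0$ and $\hat\Omega=n(M/m+\omega I)$, transformed back to the original coordinates.

\paragraph{Step 3: the ideal iteration.}
Suppose first that each $\widehat Z_j$ has exactly its target law given the past. Then $\delta_j=y_j-\beta$ satisfies
\[
\delta_j=E\delta_{j+1}+\sqrt{\tau_j}\,G_j+\alpha_jz\quad(j\ge1),\qquad
\delta_0=E\delta_1+(M/m)^{1/2}G_0+\alpha_0z ,
\]
with independent standard Gaussian vectors $G_j$. Thus $\delta_0$ is Gaussian. Its mean $E^{K+1}\delta_{K+1}$ has norm at most $2^{-K}$. With $T=E/\rho$, its covariance is
\[
\frac Mm+\omega\Big[\frac1{2K}\sum_{j=1}^KT^{2j}+\Big(\sum_{j=0}^Ka_jT^j\Big)^2\Big].
\]
The matrix $T$ is symmetric and $\|T\|\le1/2$. By the definition of $a$, the bracket is within $C2^{-K}$ of $I$ in operator norm. The unknown matrix $E$ has cancelled. Since $M\succeq cI$, the law of $\delta_0$ is within $C\sqrt n\,2^{-K}\le n^{-A-2}$ of $\Nc(0,\hat\Omega/n)$.

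\paragraph{Step 4: coupling with the actual iteration.}
It is likely that $z$ and all the $G_j$ have norm at most $C\sqrt{\bar d}$. On this event, summing the geometric series in the recursion gives, for $1\le j\le K+1$,
\[
|\delta_j|\le C\eta^{5/2}+C\sqrt{\omega\bar d}\,\rho^{-j}=C\eta^{5/2}+C\eta^{7/2}L^{-2}\rho^{-j}.
\]
Since $\rho=\eta^2/K$ and $K\asymp L$, it follows that
\[
|\delta_1|\le\eta,\qquad (1+|\delta_{j+1}|)^2\le C\eta^{-1}\rho^{2-2j}\quad(1\le j\le K).
\]
On the other hand, $n'\tau_j\ge c\eta^{-2}\rho^{2-2j}$. By \eqref{eq:score}, Theorem~\ref{thm:main} therefore applies at every step $j\ge1$. By \eqref{eq:M}, it also applies at step $j=0$.

At each step the truncation term is at most $n^{-A-2}$. The exponent in the other term is at least $cn'/(dL^2)\ge cL/\eta^5$ for $j\ge1$, and at least $c\eta^3n/(dL^2)\ge cL/\eta^3$ for $j=0$. So each step is within $Cn^{-A-2}$ of its ideal version, conditionally on the past, as long as the bounds on $\delta_{j+1}$ hold. Coupling the steps one at a time, the two iterations coincide except with probability $CKn^{-A-2}$.

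The matrix $\hat\Omega$ depends only on the pilots, so $(\hat\beta,\hat\Omega)$ is an $n^{-A}$-Gaussian pair for $\beta$. Finally, in the working coordinates both $\hat\Omega$ and $\Omega$ are within $C\eta$ of $H$, and $H\succeq cI$. Hence $\|\Omega^{-1/2}\hat\Omega\,\Omega^{-1/2}-I\|\le C\eta$, and this quantity does not depend on the coordinates. \qed

\end{document}
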